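\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title{On the unramified cohomology of cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
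We prove that on a smooth cubic hypersurface of dimension $n>2^{k-1}$, over any field of characteristic zero, every unramified class of degree $k$ with coefficients in $\Z/2$ is constant. The bound is optimal for $2\le k\le 4$. As an application, the Chow group of codimension three cycles on a smooth complex cubic of dimension at least nine is infinite cyclic.
\end{abstract}
\maketitle

\section{Introduction}

Unramified cohomology is one of the basic stable birational invariants. Its use goes back to Artin and Mumford \cite{AM} in degree two, and to Colliot-Th\'el\`ene and Ojanguren \cite{CTO} in higher degree. Together with Schreieder's specialization method \cite{Sch}, it has recently given the stable irrationality of very general hypersurfaces of degree at least four in all dimensions \cite{Hot, BBPZ}. In these works the unramified classes live on singular degenerations. Much less is known about the unramified cohomology of a smooth hypersurface itself.

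For a smooth cubic $X\subset\Pp^{n+1}_F$ over a field $F$, the problem is to decide when the natural map
\begin{equation}\label{map}
H^k(F,\Z/2)\longrightarrow H^k_{\nr}(X/F,\Z/2)
\end{equation}
is bijective. If $F=\C$ and $k>0$, this asks whether the right hand side is zero.

The known results are as follows. For $k\le2$ and $n>k$, the map is bijective by the Lefschetz theorems. In degree three the problem is governed by cycles of codimension two \cite{CTV}. Complex cubic fourfolds are covered by Voisin's proof of the integral Hodge conjecture for them \cite{Voi07}. Extensions of the ground field were studied by Auel, Colliot-Th\'el\`ene and Parimala \cite{ACP}, and Fano hypersurfaces of higher dimension by Colliot-Th\'el\`ene \cite{CT17}. Voisin \cite{Voi12} related degree four to torsion cycles of codimension three. Following work of Mboro \cite{Mbo}, Fu and Tian \cite{FT} proved that the unramified cohomology of a complex cubic fivefold vanishes in all positive degrees. As far as we know, no Lefschetz type theorem for \eqref{map} was available in any degree $k\ge4$. Even for generic diagonal hypersurfaces, the results of \cite{CTS} stop at $k=3$.

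In this article we prove such a theorem in every degree.

\begin{thm}\label{main}
Let $X\subset \Pp^{n+1}_F$ be a smooth cubic hypersurface over a field $F$ of characteristic zero, and let $k\ge1$. If $n>2^{k-1}$, then the map \eqref{map} is bijective.

If moreover $X$ contains a line defined over $F$, then the same holds with coefficients in $\Q/\Z(k-1)$. In particular, $H^k_{\nr}(X/F,\Q/\Z(k-1))=0$ when $F$ is algebraically closed and $n>2^{k-1}$.
\end{thm}

One might expect the range $n>k$, or $n>2k-2$, by analogy with the Lefschetz theorem for cohomology or with its conjectural version for Chow groups. Both guesses fail in degree four.

\begin{thm}\label{sharp}
Let $k\in\{2,3,4\}$ and $2\le n\le 2^{k-1}$. There is a smooth cubic of dimension $n$ over $\R$ for which \eqref{map} is not surjective.
\end{thm}

This settles the first open degree over arbitrary fields: for $n\ge 2$, the group $H^4_{\nr}(X/F,\Z/2)$ is constant for all smooth cubic $n$-folds in characteristic zero if and only if $n\ge9$.

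Here is the idea of the proof of Theorem \ref{main}. Let $K=F(X)$, and let $Q$ be the quadric over $K$ defined by the second fundamental form of $X$ at its generic point. Its points are the lines having triple contact with $X$ there. As in Roitman's argument \cite{Roi}, these lines show that an unramified class becomes constant over $K(Q)$. Thus it suffices to show that
\[ H^k(K,\Z/2)\longrightarrow H^k(K(Q),\Z/2) \]
is injective. For $n>2^k$ this holds for every quadric of dimension $n-2$, by a theorem of Orlov, Vishik and Voevodsky \cite{OVV}. For $2^{k-1}<n\le 2^k$ it fails for Pfister neighbors, so the geometry of $X$ has to be used. In that range a class in the kernel splits off a motive of rank two from a subquadric of $Q$. We exclude this by the following result, which holds for every smooth cubic and not only for a very general one.

\begin{thm}\label{second}
Let $X$ be a smooth cubic of dimension $n\ge3$ over a field of characteristic zero. The quadric $Q$ is anisotropic. If $n$ is odd, then the Chow motive of $Q$ with coefficients in $\Z_{(2)}$ is indecomposable.
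\end{thm}

The point is that the polar quadric of a cubic depends linearly on the pole. Hence the fiber square of the family of polar quadrics is a projective bundle outside a small subset, and its cycles satisfy a congruence modulo $4$. Colliot-Th\'el\`ene and Levine \cite{CTL} used the total space of a linear system in a similar way to study zero-cycles on its generic member.

Hartshorne \cite{Har} asked whether a weak Lefschetz theorem holds for Chow groups. For hypersurfaces of small degree there are positive answers with rational coefficients \cite{Par, ELV}. Theorem \ref{main} gives an integral one.

\begin{cor}\label{chow}
Let $X$ be a smooth complex cubic of dimension $n\ge9$. Then $\CH^3(X)$ is infinite cyclic, generated by the cube of the hyperplane class.
\end{cor}

We do not decide whether the unramified cohomology of a complex cubic vanishes in all positive degrees. In degree four, this question remains open in dimensions $6$, $7$ and $8$. We also do not know whether the bound in Theorem \ref{main} is optimal for $k\ge5$.

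Section 2 collects what we need about unramified and motivic cohomology. Theorem \ref{second} is proved in Section 3, and Theorem \ref{main} and Corollary \ref{chow} in Section 4. The examples are constructed in Section 5.

\section{Preliminaries}

All fields have characteristic zero. The material in this section is known. We include the short deductions needed to put it in the form in which it is used.

\subsection{Unramified cohomology}
Let $X$ be a smooth projective geometrically integral variety over $F$, with function field $K$. Let $A$ be one of the Galois modules $\mu_m^{\otimes j}$ or $\Q/\Z(j)$. The group $H^k_{\nr}(X/F,A)$ consists of the classes in $H^k(K,A)$ whose residue along every prime divisor of $X$ is zero. It equals $H^0(X,\cH^k(A))$, where $\cH^k(A)$ is the Zariski sheaf associated with \'etale cohomology.

Fix $\alpha\in H^k_{\nr}(X/F,A)$. For every extension $L/F$, evaluation at closed points followed by corestriction defines a homomorphism
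\[ \CH_0(X_L)\longrightarrow H^k(L,A),\qquad z\longmapsto\alpha(z). \]
It commutes with extensions of $L$. If $\eta\in X(K)$ is the generic point, then $\alpha(\eta)=\alpha$. We refer to \cite{Mer} for these facts.

We also use the norm residue theorem \cite{V03, V11}, in two forms.

\begin{enumerate}
\item[(N1)] For a field $E$, the group $H^{k-1}(E,\Q/\Z(k-1))$ is divisible. Hence, for a prime $\ell$, the group $H^k(E,\mu_\ell^{\otimes (k-1)})$ is identified with the $\ell$-torsion of $H^k(E,\Q/\Z(k-1))$.
\item[(N2)] On smooth schemes, the motivic complex $\Z/\ell(q)$ is isomorphic to $\tau_{\le q}R\pi_*\mu_\ell^{\otimes q}$. Here $\pi$ is the morphism from the \'etale site to the Zariski site.
\end{enumerate}

\subsection{Classes killed by a quadric}
Let $k\ge2$ and $b=2^{k-1}-1$. Let $Q$ be a smooth anisotropic quadric of dimension $b$ over a field $K$. Denote by $\cX$ the \v Cech simplicial scheme of $Q$, and by $\widetilde\cX$ the cone of $\cX_+\to(\operatorname{Spec}K)_+$. We write $H^{p,q}$ for motivic cohomology with coefficients in $\Z/2$. The Milnor operation $\mathsf Q_i$ has bidegree $(2^{i+1}-1,2^i-1)$, so it raises $p-q$ by $2^i$. These operations commute.

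\begin{thm}[Voevodsky]\label{voe}
In this situation the following hold.
\begin{enumerate}
\item For $0\le i\le k-1$, the complex $(\widetilde H^{*,*}(\widetilde\cX),\mathsf Q_i)$ is exact.
\item Suppose that $\delta\in H^{k,k-1}(\cX)$ satisfies $\mathsf Q_{k-1}\cdots\mathsf Q_0(\delta)\neq0$. Then the motive $M(Q)$ with coefficients in $\Z_{(2)}$ has a direct summand $R$ which lies in a distinguished triangle
\[ M(\cX)(b)[2b]\longrightarrow R\longrightarrow M(\cX)\longrightarrow M(\cX)(b)[2b+1]. \]
\end{enumerate}
\end{thm}

Part (1) is \cite[Corollary 3.8]{V03}. Part (2) is the case $l=2$ of \cite[Section 5, Theorem 5.16]{V11}; see also \cite{Sem}. It applies because $Q$ is a $\nu_{k-1}$-variety: its Milnor number $2(b+2-2^b)$ is not divisible by $4$.

The next statement belongs to the theory of binary motives of Rost, Voevodsky, and Izhboldin--Vishik \cite{IV}.

\begin{pro}\label{binary}
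Suppose that $H^k(K,\Z/2)\to H^k(K(Q),\Z/2)$ is not injective. Then $M(Q)$ has a direct summand which becomes $\Z_{(2)}\oplus\Z_{(2)}(b)[2b]$ over $\overline K$.
\end{pro}

\begin{proof}
The \'etale cohomology of $\cX$ is that of $K$, and $H^0(\cX,\cH^k(\Z/2))$ is a subgroup of $H^k(K(Q),\Z/2)$. So (N2) gives an exact sequence
\[ H^{k,k-1}(\cX)\longrightarrow H^k(K,\Z/2)\longrightarrow H^k(K(Q),\Z/2). \]
Hence there is a non-zero $\delta\in H^{k,k-1}(\cX)$.

By (N2), the map $H^{p,q}(K)\to H^{p,q}(\cX)$ is bijective for $p\le q$. Also $H^{p,q}(K)=0$ for $p>q$. The long exact sequence of the cone therefore gives
\[ \widetilde H^{p,q}(\widetilde\cX)=0\ \text{ for } p-q\le1,\qquad H^{p,q}(\cX)\cong\widetilde H^{p+1,q}(\widetilde\cX)\ \text{ for } p>q, \]
and this isomorphism commutes with the Milnor operations.

Let $\delta_0\in\widetilde H^{k+1,k-1}(\widetilde\cX)$ be the image of $\delta$, and put $\delta_{i+1}=\mathsf Q_i(\delta_i)$. The class $\delta_i$ has $p-q=2^i+1$. If $\delta_{i+1}=0$ for some $i\le k-1$, then by Theorem \ref{voe}(1) the class $\delta_i$ is the image of a class with $p-q=1$, so $\delta_i=0$. As $\delta_0\neq0$, we conclude that $\delta_k\neq0$. Thus Theorem \ref{voe}(2) applies.

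Over $\overline K$ we have $M(\cX)=\Z_{(2)}$, and the triangle splits because the motivic cohomology of a field vanishes in bidegree $(2b+1,b)$.
\end{proof}

\section{the second fundamental form}

The goal of this section is Theorem \ref{second}. Let $V$ be an $F$-vector space of dimension $n+2$ with $n\ge3$, and let $P=\Pp(V)$ be the space of lines in $V$. Let $X\subset P$ be the smooth cubic defined by $f(x)=T(x,x,x)$, where $T$ is a symmetric trilinear form. Since $X$ is smooth, the polar map
\[ g\colon P\longrightarrow\Pp(V^*),\qquad y\longmapsto T(\,\cdot\,,y,y) \]
is a morphism. It satisfies $g^*\Oo(1)=\Oo(2)$, and so it is finite.

Put $K=F(X)$. We use the letter $\eta$ both for the generic point of $X$ and for a vector in $V_K$ representing it. The tangent hyperplane at $\eta$ is given by
\[ \eta^\perp=\{w\in V_K\mid T(\eta,\eta,w)=0\}. \]

\begin{defn}
The \emph{second fundamental form} of $X$ is the quadratic form $q(w)=T(\eta,w,w)$ on the $n$-dimensional space $\eta^\perp/K\eta$. We denote by $Q\subset\Pp^{n-1}_K$ the quadric $q=0$.
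\end{defn}

The radical of $q$ is the kernel of the differential of $g|_X$ at $\eta$. A finite morphism is generically unramified in characteristic zero. Hence $Q$ is smooth of dimension $n-2$.

We first prove a congruence for cycles on the fiber square of the family of polar quadrics,
\[ W=\{(x,y,z)\in P\times P\times P\mid T(x,y,y)=T(x,z,z)=0\}. \]
Let $H$, $u$, $v$ be the hyperplane classes of the three factors. For a cycle $Z$ of dimension $2n$ on $W$, set
\begin{align*}
a_j(Z)&=\deg\big(H^{n+1}u^jv^{n-1-j}\cdot Z\big), && 0\le j\le n-1,\\
b_j(Z)&=\deg\big(H^{n}u^jv^{n-j}\cdot Z\big), && 1\le j\le n-1.
\end{align*}

\begin{pro}\label{cong}
Let $Z$ be a cycle of dimension $2n$ on $W$ which is supported on $X\times P\times P$. Then
\[ b_1(Z)\equiv b_2(Z)\equiv\dots\equiv b_{n-1}(Z)\pmod 4. \]
\end{pro}

\begin{proof}
Let $\Gamma=\{(y,z)\mid g(y)=g(z)\}\subset P\times P$, and let $U$ be its complement. Write $W_\Gamma$ and $W_U$ for their preimages in $W$.

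Over $U$, the two equations of $W$ are independent linear conditions on $x$. So $W_U\to U$ is the projective bundle of a rank $n$ subbundle of $V\otimes\Oo_U$, with tautological class $H$, and $\dim W_U=3n+1$. As $g$ is finite, we have $\dim\Gamma=n+1$ and $\dim W_\Gamma=2n+1$. Hence $W$ is a complete intersection in $P\times P\times P$, of class $(H+2u)(H+2v)$.

The Chow group of $U$ is spanned by monomials in $u$ and $v$. By the projective bundle formula and the localization sequence \cite[Theorem 3.3 and Proposition 1.8]{Ful}, we can write
\[ [Z]=S(H,u,v)\cap[W]+[Z']\quad\text{in }\CH_{2n}(W), \]
where $S$ is a homogeneous polynomial of degree $n+1$ with integer coefficients, and $Z'$ is supported on $W_\Gamma$.

On $\Gamma$ both $2u$ and $2v$ are pull-backs of the hyperplane class of $\Pp(V^*)$ by the same morphism. Thus $u$ and $v$ are numerically equivalent on $W_\Gamma$. It follows that $a'=a_j(Z')$ and $b'=b_j(Z')$ do not depend on $j$.

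Write $S\equiv S_0+HS_1\pmod{H^2}$, where $S_0,S_1\in\Z[u,v]$ and
\[ S_0=\sum_{i=0}^{n+1}s_i\,u^iv^{n+1-i}. \]
Then
\[ (H+2u)(H+2v)\,S\equiv 4uvS_0+H\big(2(u+v)S_0+4uvS_1\big)\pmod{H^2}. \]
The number $a_j(S\cap[W])$ is the coefficient of $u^{n+1-j}v^{j+2}$ in this polynomial, and $b_j(S\cap[W])$ is the coefficient of $Hu^{n+1-j}v^{j+1}$. Therefore
\begin{align}
a_j(Z)&=4s_{n-j}+a', \label{eqa}\\
b_j(Z)&\equiv 2(s_{n-j}+s_{n+1-j})+b'\pmod4. \label{eqb}
\end{align}

Since $Z$ is supported on $X\times P\times P$ and $\dim X=n$, we have $H^{n+1}\cdot Z=0$. So $a_j(Z)=0$ for $0\le j\le n-1$, and \eqref{eqa} gives $s_1=s_2=\dots=s_n$. For $1\le j\le n-1$, both indices in \eqref{eqb} lie between $1$ and $n$. Hence $b_j(Z)\equiv b'\pmod 4$.
\end{proof}

We now pass to correspondences on $Q$. Denote again by $u$ and $v$ the two hyperplane classes on $Q\times Q$. For a cycle $\rho$ of dimension $n-2$ on $Q\times Q$, set
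\[ d_i(\rho)=\deg\big(u^iv^{n-2-i}\cdot\rho\big),\qquad 0\le i\le n-2. \]

\begin{cor}\label{degrees}
The integers $d_0(\rho),\dots,d_{n-2}(\rho)$ are congruent to each other modulo $4$.
\end{cor}

\begin{proof}
We may assume that $\rho$ is an integral subvariety. Let
\[ \hat\rho\subset\Pp(\eta^\perp)\times\Pp(\eta^\perp) \]
be the closure of the preimage of $\rho$ under the projection from $\eta$ in both factors. It has dimension $n$. If we cut each factor by a hyperplane not containing $\eta$, we recover a copy of $\rho$. Thus
\[ \deg\big(u^{i+1}v^{n-1-i}\cdot\hat\rho\big)=d_i(\rho). \]

For $w\in\eta^\perp$ and any scalar $s$, we have $T(\eta,s\eta+w,s\eta+w)=q(w)$. So $\hat\rho$ lies in the fiber of $W$ over the point $\eta$ of the first factor. Let $Z$ be its closure in $X\times P\times P$. This is a subvariety of $W$ of dimension $2n$. The push-forward of $u^{i+1}v^{n-1-i}\cdot Z$ to $X$ is $d_i(\rho)[X]$. Hence
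\[ b_{i+1}(Z)=3\,d_i(\rho). \]
As $3$ is invertible modulo $4$, the claim follows from Proposition \ref{cong}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
If $Q$ had a $K$-point $y$, then $\rho=\{y\}\times Q$ would have $d_0(\rho)=2$ and $d_1(\rho)=0$. This contradicts Corollary \ref{degrees}.

Suppose that $n$ is odd. For $0\le i\le n-2$, the group $\CH^i(Q_{\overline K})$ is infinite cyclic, and it is spanned rationally by the $i$-th power of the hyperplane class. A correspondence $\rho\in\CH_{n-2}(Q\times Q)\otimes\Z_{(2)}$ acts on it by a scalar $e_i\in\Z_{(2)}$. Since $Q$ has degree two, $d_i(\rho)=2e_i$. By Corollary \ref{degrees}, all the $e_i$ are congruent modulo $2$.

If $\rho$ is a projector, then each $e_i$ is $0$ or $1$, so they are all equal. Hence $\rho_{\overline K}$ is zero or the identity. By Rost's nilpotence theorem \cite[Theorem 67.1]{EKM}, a projector on a quadric which vanishes over $\overline K$ is zero. So $\rho$ itself is zero or the identity.
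\end{proof}

\section{constancy of unramified classes}

We keep the notation of Section 3. Let $h\in\CH_0(X)$ be the intersection of $X$ with a line of $P$. This class has degree three and does not depend on the line.

\begin{lem}\label{flex}
Let $L=K(Q)$. Then $3[\eta]=h$ in $\CH_0(X_L)$.
\end{lem}

\begin{proof}
The quadric $Q$ has an $L$-point. It gives a vector $w\in V_L$, not proportional to $\eta$, with $T(\eta,\eta,w)=T(\eta,w,w)=0$. On the line $\lambda$ spanned by $\eta$ and $w$ we have
\[ f(s\eta+tw)=t^3f(w). \]
If $f(w)\neq0$, then $\lambda$ meets $X$ in the cycle $3[\eta]$. If $f(w)=0$, then $\lambda\subset X_L$, and the intersection product is $c_1(\Oo(3))\cap[\lambda]=3[\eta]$.
\end{proof}

\begin{pro}\label{inj}
Suppose that $k\ge3$ and $n>2^{k-1}$. Then the map $H^k(K,\Z/2)\to H^k(K(Q),\Z/2)$ is injective.
\end{pro}

\begin{proof}
The generic member of a general pencil of hyperplane sections of $X$ is a smooth cubic of dimension $n-1$ over $F(t)$. Its function field is $K$, and its second fundamental form is the restriction of $q$ to a hyperplane. Performing this step $n-2^{k-1}-1$ times, we obtain a smooth cubic $X'$ of dimension $2^{k-1}+1$ over a subfield of $K$. It has function field $K$, and its quadric $Q'$ is a linear section of $Q$.

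Let $\beta\in H^k(K,\Z/2)$ vanish over $K(Q)$. Since $Q$ has a point over $K(Q')$, the field $K(Q'\times Q)$ is purely transcendental over $K(Q')$. The class $\beta$ vanishes over the former field, and hence over the latter.

The quadric $Q'$ has dimension $b=2^{k-1}-1\ge3$. By Theorem \ref{second}, it is anisotropic and its motive is indecomposable. Over $\overline K$ this motive is a sum of $b+1\ge4$ Tate motives, so it has no direct summand of rank two. Proposition \ref{binary} now shows that $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $k=1$ and $n\ge2$, the theorem holds because $X$ is geometrically simply connected. For $k=2$ and $n\ge3$, it holds because $\Br(F)\to\Br(X)$ is bijective \cite[Proposition A.1]{PV}. So assume $k\ge3$, and put $L=K(Q)$.

A constant class $c\in H^k(F,\Z/2)$ satisfies $c(h)=3c=c$. Hence \eqref{map} is injective. Given $\alpha\in H^k_{\nr}(X/F,\Z/2)$, put $c=\alpha(h)\in H^k(F,\Z/2)$. By Lemma \ref{flex},
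\[ \alpha_L=3\,\alpha(\eta)_L=\alpha(h)_L=c_L. \]
By Proposition \ref{inj}, we get $\alpha=c_K$. This proves the first assertion.

Suppose now that $X$ contains a line over $F$, and let $p$ be an $F$-point of this line. Then $h=3[p]$, and Lemma \ref{flex} gives $3([\eta]-[p])=0$ in $\CH_0(X_L)$. On a cubic containing a line, zero-cycles of degree zero are killed by $2$ over every extension field \cite[Corollary 2.3]{ACP}. Thus
\[ 2([\eta]-[p])=0\ \text{ in }\CH_0(X_K),\qquad [\eta]=[p]\ \text{ in }\CH_0(X_L). \]
Let $\alpha\in H^k_{\nr}(X/F,\Q/\Z(k-1))$ and $\beta=\alpha-\alpha(p)_K$. Then $2\beta=0$ and $\beta_L=0$. By (N1), applied to both $K$ and $L$, the class $\beta$ lies in the kernel of $H^k(K,\Z/2)\to H^k(L,\Z/2)$. Hence $\beta=0$ by Proposition \ref{inj}, and $\alpha$ is constant. Injectivity follows by evaluating at $p$.

Finally, over an algebraically closed field every cubic of dimension at least two contains a line.
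\end{proof}

\begin{proof}[Proof of Corollary \ref{chow}]
We first show that $\CH^3(X)$ has no torsion. Let $\ell$ be a prime. By (N2) there is an exact sequence
\[ H^4_{\nr}(X/\C,\mu_\ell^{\otimes3})\longrightarrow H^5(X,\Z/\ell(3))\longrightarrow H^5_{\et}(X,\mu_\ell^{\otimes3}), \]
where the middle term is motivic cohomology. The first term is zero by Theorem \ref{main} and (N1). The last term is zero by the weak Lefschetz theorem. The Bockstein map sends the middle term onto the $\ell$-torsion of $H^6(X,\Z(3))=\CH^3(X)$. So this torsion is zero.

The rest is the argument of Bloch--Srinivas and Paranjape. By \cite{ELV}, a cubic in $\Pp^{n+1}$ has $\CH_i(X)\otimes\Q=\Q$ for all $i\le r$ whenever $\binom{r+3}{r+1}\le n+1$. As $n\ge9$, we may take $r=2$. The generalized decomposition of the diagonal (\cite{Par}, \cite[Theorem 10.29]{Voi03}) then gives
\[ m[\Delta_X]=Z_1+Z_2\quad\text{in }\CH^n(X\times X) \]
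for some $m>0$. Here $Z_1$ is a combination of products of subvarieties of complementary dimensions, and $Z_2$ is supported on $Y\times X$ with $Y\subset X$ closed of pure codimension three. After increasing $m$, we may lift $Z_2$ to $\widetilde Y\times X$, where $\widetilde Y\to Y$ is a resolution.

Let $z\in\CH^3(X)$ be homologically trivial. Then $Z_1^*z=0$. The class $Z_2^*z$ is the push-forward of a homologically trivial element of $\CH^0(\widetilde Y)$, so it is also zero. Hence $mz=0$, and so $z=0$. Therefore $\CH^3(X)$ embeds in $H^6(X,\Z)$. By the weak Lefschetz theorem, this group is infinite cyclic and generated by the cube of the hyperplane class.
\end{proof}

\section{examples in the critical dimensions}

The examples are linear sections of the determinant of Hermitian $3\times3$ matrices. The class is the product of a constant symbol and a function. Classes of this shape were used on singular cubics by Colliot-Th\'el\`ene \cite{CT18}.

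\medskip\noindent{\bf Setup.}
Let $k\in\{2,3,4\}$ and $a=2^{k-1}$. Let $\mathbb A$ be the real algebra of complex numbers, quaternions or octonions, of dimension $a$. Its norm $N$ is a sum of $a$ squares. This is the Pfister form attached to the symbol
\[ \gamma=(-1,\dots,-1)\in H^{k-1}(\R,\Z/2). \]
Hence $\gamma\cup(c)=0$ for every non-zero value $c$ of $N$ over an extension of $\R$.

Let $J$ be the real Jordan algebra of Hermitian $3\times3$ matrices over $\mathbb A$. It has dimension $3a+3$. It carries a cubic form $\det$ and a quadratic adjoint map $x\mapsto x^\#$. We use the following standard facts; see \cite[Chapter 5]{SV} and \cite[Chapter IV]{Zak}.

\begin{enumerate}
\item[(J1)] One has $(x^\#)^\#=\det(x)\,x$ and $(x^\#)_{33}=x_{11}x_{22}-N(x_{12})$.
\item[(J2)] The cubic $\{\det=0\}\subset\Pp(J)$ is geometrically integral. Its singular locus is $\{x^\#=0\}$, which has dimension $2a$ and hence codimension $a+2$ in $\Pp(J)$.
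\item[(J3)] The trace form of $J$ is non-degenerate, and the primitive idempotents span $J$. Any two of them are orthogonal to a common third one. An orthogonal pair is carried to the pair $e_1=\diag(1,0,0)$, $e_2=\diag(0,1,0)$ by an automorphism of $J$.
\end{enumerate}

For a primitive idempotent $e$, consider the non-zero quadratic form $f_e(x)=\tr(e\circ x^\#)$ on $J$.

\begin{lem}\label{norm}
If $e$ and $e'$ are orthogonal primitive idempotents, then there is a quadratic map $\nu\colon J\to\mathbb A$ such that $f_ef_{e'}\equiv N(\nu)\pmod{\det}$.
\end{lem}

\begin{proof}
By (J3) we may assume that $e=e_1$ and $e'=e_2$. Then (J1) gives
\[ (x^\#)_{11}(x^\#)_{22}-N\big((x^\#)_{12}\big)=\det(x)\,x_{33}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By (J3), there is a finite set $E$ of primitive idempotents which spans $J$, contains $e_1$ and $e_2$, and is connected for the relation of orthogonality.

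Let $2\le n\le a$, and let $\Lambda\subset\Pp(J)$ be a real linear subspace of dimension $n+1$. Put $X=\Lambda\cap\{\det=0\}$. By (J2) and Bertini's theorem, the following conditions hold on a dense Zariski open subset of the Grassmannian:
\begin{itemize}
\item $\Lambda$ does not meet $\{x^\#=0\}$, even over $\C$;
\item $X$ is smooth;
\item no $f_e$ with $e\in E$ vanishes identically on $X$.
\end{itemize}
The real points of this open set are dense in the Euclidean topology.

The line spanned by the identity and $\diag(0,1,2)$ meets $\{\det=0\}$ transversally in three real points. Two of them are $\diag(0,1,2)$, where $f_{e_1}=2$, and $\diag(-1,0,1)$, where $f_{e_2}=-1$. Choose $\Lambda$ satisfying the three conditions and close to a subspace containing this line. Then $X$ has real points $p_1$ and $p_2$ with $f_{e_1}(p_1)>0$ and $f_{e_2}(p_2)<0$.

For $e\in E$ and a non-zero real linear form $l$ on $\Lambda$, set
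\[ \alpha=\gamma\cup(f_e/l^2)\in H^k(\R(X),\Z/2). \]
This class does not depend on $l$. By Lemma \ref{norm} and the connectedness of $E$, it does not depend on $e$ either. At every point of the scheme $X$ we have $x^\#\neq0$, so we can choose $e$ and $l$ for which $f_e/l^2$ is a unit there. Hence $\alpha$ is unramified.

Finally, $\alpha(p_1)=0$, while $\alpha(p_2)=\gamma\cup(-1)\neq0$ in $H^k(\R,\Z/2)$. Therefore $\alpha$ is not constant.
\end{proof}

\begin{rk}
For $k=4$ and $n=8$, the class $\alpha-\alpha(h)$ is a non-zero element of the kernel of $H^4(K,\Z/2)\to H^4(K(Q),\Z/2)$. So the bound in Proposition \ref{inj} is also optimal in degree four.
\end{rk}

The table below summarizes the results for $n\ge2$.

\begin{center}
\begin{tabular}{|c|c|l|}
\hline
Degree & \eqref{map} is always bijective for & Non-constant classes exist for\\
\hline
$2$ & $n\ge3$ & $n=2$ \quad (complex numbers)\\
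$3$ & $n\ge5$ & $n\le4$ \quad (quaternions)\\
$4$ & $n\ge9$ & $n\le8$ \quad (octonions)\\
$k\ge5$ & $n\ge2^{k-1}+1$ & exact range not known\\
\hline
\end{tabular}
\end{center}

\end{document}
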